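\documentclass[a4paper,10pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bits}{\{0,1\}}
\newcommand{\lab}{\mathsf{lab}}
\newcommand{\tst}{\mathsf{test}}
\newcommand{\nxt}{\mathsf{next}}
\newcommand{\opn}{\mathsf{open}}
\newcommand{\Setup}{\mathit{Setup}}
\newcommand{\Gen}{\mathit{Gen}}
\newcommand{\Samp}{\mathit{Samp}}
\newcommand{\Eval}{\mathit{Eval}}
\newcommand{\Inv}{\mathit{Inv}}
\newcommand{\adv}{\mathit{adv}}
\newcommand{\err}{\mathit{err}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}

\title{On Trapdoor Permutations, Sparse Domains,\\ and Oblivious Transfer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
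\maketitle

\begin{abstract}
An oracle is constructed relative to which trapdoor permutations exist, in the
textbook sense, while semi-honest oblivious transfer does not, whatever the
number of rounds. Hence no relativizing or fully black-box construction bases
oblivious transfer on arbitrary, non-enhanced trapdoor permutations. The
separation holds even for efficiently recognizable domains whose density is only
just negligible, which matches Haitner's construction from dense domains. On the
positive side, neither density nor enhancement is needed when fresh keys can be
generated over an existing domain.
\end{abstract}

\section{Introduction}

Trapdoor permutations~\cite{Yao82} are among the oldest general assumptions of
public-key cryptography. One of their main applications is the oblivious
transfer protocol of Even, Goldreich and Lempel~\cite{EGL85}, in which a
receiver learns one of two bits held by a sender, \emph{without} learning the
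other one and \emph{without} revealing which one it chose. Since oblivious
transfer suffices for general secure computation~\cite{GMW87,Kil88}, the latter
was for many years said to follow from any collection of trapdoor permutations.

The argument has a gap. In the standard definition~\cite{Gol01}, each permutation
comes with its own domain and with an algorithm for sampling from it. Inversion
must be hard given the sample, but may be easy given the \emph{coins} behind the
sample, in which case the protocol is insecure. Goldreich repaired the proof by
introducing \emph{enhanced} trapdoor permutations, which remain one-way when the
coins are known~\cite[Appendix~C]{Gol04}; see also~\cite{Rot10,GR13}.
Haitner~\cite{Hai04} showed that one can do without the enhancement if the domain
contains a noticeable fraction of all strings of its length.

Does oblivious transfer follow from trapdoor permutations \emph{as originally
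defined}? Two kinds of negative results come close to this question. Gertner et
al.~\cite{GKMRV00} separate oblivious transfer from public-key encryption and
injective trapdoor \emph{functions}, and Mahmoody, Maji and
Prabhakaran~\cite{MMP14} extend the separation to other two-party tasks. Their
oracles supply no trapdoor permutation. Hajiabadi~\cite{Haj18} proves that
standard trapdoor permutations cannot be turned into enhanced ones in a fully
black-box way. This closes one route to oblivious transfer, but says nothing
about interactive protocols which take another.

We give a negative answer for all relativizing constructions. There is an oracle
relative to which trapdoor permutations exist and are exponentially hard to
invert, even for nonuniform adversaries, while every candidate oblivious transfer
protocol is either incorrect or broken by a semi-honest party, on all large
security parameters. Keys and domain elements are efficiently recognizable, and
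the density of the domains can be made arbitrarily close to noticeable. The
oracle and the main theorem are in Section~\ref{sect:oracle}, and one-wayness is
proved in Section~\ref{sect:oneway}.

The attack rests on a property of \emph{all} two-party protocols which use the
oracle. After the execution, each party can compute, on its own, one and the same
string, conditioned on which the two views are almost independent. Oblivious
transfer is incompatible with such a string. This is the subject of
Section~\ref{sect:common}, whose proofs are self-contained.

In our oracle every key has a domain of its own, and this turns out to be
essential. Section~\ref{sect:shared} builds oblivious transfer from any
collection in which one can generate fresh keys over a given domain, however
sparse the domain and however revealing the coins of its sampler.

\section{A First Look at Samplers and Oblivious Transfer}\label{sect:look}

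Let us start from the classic protocol. The sender, who holds bits $m_0$ and
$m_1$, generates a permutation $f_\alpha$ and keeps its trapdoor. The receiver,
who holds a bit $c$, computes
\[
x\leftarrow\Samp(\alpha),\qquad y_c=f_\alpha(x),\qquad
y_{1-c}\leftarrow\Samp(\alpha),
\]
and sends $y_0,y_1$. The sender masks each $m_i$ with a hard-core bit of
$f_\alpha^{-1}(y_i)$. Now replace the sampler by one which runs the old sampler
and then applies $f_\alpha$. The collection still satisfies the definition, but
the receiver knows both preimages.

This example defeats one sampler and one protocol. To defeat all of them, we take
the domain of $f_\alpha$ to be a cycle of length $2^n$ whose positions carry long
random labels, and let $f_\alpha$ move one position forward. Anybody can go from
a position to its label, and from a label to the next one. Going from a label to
its position requires the trapdoor. Since valid labels are too rare to be
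guessed, a receiver has only two ways of obtaining one. It can choose a position,
in which case it knows all the preceding labels too. Or it can walk forward from
a label supplied by the sender, in which case the sender can walk along.

Turning this into an attack on an arbitrary protocol raises three difficulties.
\begin{itemize}
\item Relative to a random function, an \emph{eavesdropper} can learn everything
which correlates the two parties~\cite{IR89,BM17}. Here key agreement is
possible, so the common information has to be computed from private views, and
both parties must arrive at the same result.
\item With an encryption oracle, whoever creates a ciphertext knows its
plaintext. With a permutation, a party can create valid labels at positions it
does \emph{not} know, and these labels may already occur in the other party's
view.
\item One cannot simply disclose the successor of every label that is likely to
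be held by somebody. Each disclosure makes a new label likely, and the process
would run around the whole cycle.
\end{itemize}
Our proof lets the parties answer each other's questions about labels, by
announcements that the listener could have predicted with the oracle. Only labels
which are likely to be used in the \emph{very next} call are treated this way.
The labels held by the parties then lie on a few short arcs, whose total length
does not depend on the accuracy we aim for.

\section{Names, Labels, and the Oracle}\label{sect:oracle}

We first fix the two primitives, and then describe the oracle which separates
them.

\subsection{Preliminaries}

We write $\Delta$ for statistical distance and $[\,\cdot\,]$ for the indicator of
a condition. Logarithms are to base two. Relative to an oracle, all algorithms
and adversaries below have access to it.

\begin{definition}[Trapdoor Permutations]\label{def:tdp}
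A \emph{collection of trapdoor permutations} consists of four polynomial-time
algorithms, the first two probabilistic. $\Gen(1^n)$ outputs a key $\alpha$ and a
trapdoor $t$. $\Samp(\alpha)$ outputs a uniform element of a finite set of
strings $D_\alpha$. $\Eval(\alpha,\cdot)$ computes a permutation $f_\alpha$ of
$D_\alpha$, and $\Inv(t,\cdot)$ computes its inverse. Every family of
polynomial-size circuits, given $\alpha$ and $f_\alpha(x)$ for a uniform
$x\in D_\alpha$, must find $x$ with negligible probability.

The collection is \emph{recognizable} if one can decide in polynomial time
whether a string is a key, and whether a string belongs to $D_\alpha$. It is
\emph{enhanced} if finding $f_\alpha^{-1}(\Samp(\alpha))$ is hard even given the
coins of $\Samp$.
\end{definition}

\begin{definition}[Protocols and Views]
A \emph{protocol} is a pair $A,B$ of probabilistic interactive oracle machines,
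with common input $1^\kappa$ and independent coins. They are clocked, so that
they run in polynomial time whatever answers they receive, and the number of
rounds depends only on $\kappa$. The \emph{view} $V_P$ of a party $P$ consists of
$1^\kappa$, its coins, the messages, and the oracle answers it obtained.
\end{definition}

\begin{definition}[Oblivious Transfer]
A \emph{candidate} is a protocol in which two of the coins of the sender $A$ are
designated as $m_0,m_1$, one of the coins of the receiver $B$ is designated as
$c$, and $B$ outputs a bit $o$. A \emph{pair of attackers} consists of
probabilistic polynomial-time algorithms $\hat A,\hat B$. We put
\[
\err=\Pr[o\neq m_c],\qquad
\adv_A=2\Pr[\hat A(V_A)=c]-1,\qquad
\adv_B=2\Pr[\hat B(V_B)=m_{1-c}]-1 .
\]
The candidate is an \emph{oblivious transfer} if these three quantities are
negligible for every pair of attackers.
\end{definition}

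A protocol satisfying the usual simulation-based definition of semi-honest
security~\cite{Gol04} satisfies this one when run on random inputs. The
impossibility result therefore covers that definition as well.

\subsection{The Oracle}

\begin{definition}[Names and Labels]
At each \emph{level} $n\geq1$ there are four kinds of objects:
\begin{align*}
&\text{key names } t\in\bits^n, &
&\text{point names } (\alpha,z)\in\bits^{4n}\times\mathbb{Z}_{2^n},\\
&\text{key labels } \alpha\in\bits^{4n}, &
&\text{point labels } (\alpha,y)\in\bits^{4n}\times\bits^{8n}.
\end{align*}
They are encoded so that kind and level can be read off. The \emph{key} of a
point name or point label is its first component. The \emph{successor} of
$u=(\alpha,z)$ is $u^+=(\alpha,z+1)$.
\end{definition}

\begin{definition}[Labellings]
A \emph{labelling} $H$ maps each key name to a key label of the same level, and
each point name to a point label with the same key. In a \emph{random} labelling
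all these values are uniform and independent. A label $x$ is \emph{valid} if it
is in the image of $H$, in which case $H^{-1}(x)$ denotes its lexicographically
least preimage.
\end{definition}

The key names of one level form a \emph{block}, and so do the point names with
one key. A block of level $n$ has $2^n$ names, and each label can only come from
one block. By a union bound, a random labelling has a collision at level $n$ with
probability at most
\begin{equation}\label{eq:inj}
\binom{2^n}{2}2^{-4n}+2^{4n}\binom{2^n}{2}2^{-8n}\leq4^{-n}.
\end{equation}
In particular, it is injective with probability at least $2/3$.

\begin{definition}[The Oracle]
The oracle $\Or_H$ answers four kinds of calls:
\begin{itemize}
\item $\lab(u)$ returns $H(u)$;
\item $\tst(x)$ returns $1$ if the label $x$ is valid, and $0$ otherwise;
\item $\nxt(x)$ returns $H(H^{-1}(x)^+)$ if $x$ is a valid point label;
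\item $\opn(t,x)$ returns $H^{-1}(x)$ if $x$ is a valid point label with key
$H(t)$.
\end{itemize}
All other calls return $\bot$. The oracle $\Gamma_H$ consists of $\Or_H$ together
with a $\mathbf{PSPACE}$-complete language.
\end{definition}

An injective $H$ gives the following algorithms, which we denote collectively by
$\mathcal{F}_H$. The algorithm $\Gen(1^n)$ picks a uniform $t\in\bits^n$ and sets
$\alpha=\lab(t)$. The sampler returns $\lab(\alpha,z)$ for a uniform $z$, so that
$D_\alpha$ is the set of valid point labels with key $\alpha$. Evaluation is
$\nxt$. Finally, $\Inv(t,x)$ obtains $(\alpha,z)=\opn(t,x)$ and returns
$\lab(\alpha,z-1)$. Keys and domains are recognized by $\tst$. We can now state
the main result.

\begin{theorem}[Separation]\label{th:main}
There is an injective labelling $H$ such that, relative to $\Gamma_H$:
\begin{enumerate}
\item $\mathcal{F}_H$ is a recognizable collection of trapdoor permutations;
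\item every candidate has a pair of attackers for which
$\adv_A+\adv_B+2\,\err\geq1-1/\kappa$ for all large $\kappa$. In particular,
oblivious transfer does not exist.
\end{enumerate}
\end{theorem}

The constant $1$ is optimal, as shown by the candidate in which the receiver
sends $c$ and gets $m_c$ back. The two items are proved in the next two sections.

\section{One-Wayness}\label{sect:oneway}

We prove that $\mathcal{F}_H$ resists adversaries whose advice depends on the
oracle. Following a known method~\cite{Imp11,CGLQ20}, we first bound the
probability that a fixed adversary wins many independent trials, and then take a
union bound over the advice.

\begin{theorem}[One-Wayness]\label{th:oneway}
Almost every injective $H$ has the following property. Let $M$ be a probabilistic
oracle machine, let $n$ be large enough, and let $T=\lfloor2^{n/5}\rfloor$. With
any $T$ bits of advice and at most $T$ calls to $\Or_H$, the machine $M$ inverts
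$\mathcal{F}_H$ at level $n$ with probability at most $2^{-n/5}$.
\end{theorem}

\begin{proof}
Running time plays no role, so the $\mathbf{PSPACE}$ oracle can be ignored.
Conditioned on injectivity, the blocks of $H$ are independent uniform injections.
Fix $M$, a large $n$, the advice, and $H$ at all other levels. A \emph{trial}
picks $t$ and $z$, sets $\alpha=H(t)$, runs $M$ on $\alpha$ and $H(\alpha,z+1)$,
and succeeds if the output is $H(\alpha,z)$. Let $s(H)$ be its success
probability and let $K=T+n$. Then $\EE[s(H)^K]$ is the probability that $K$
independent trials with the same $H$ all succeed.

Say that a call \emph{touches} the name among its arguments, the preimage of the
label among its arguments, and, in the case of $\nxt$, the successor of that
preimage, whenever these exist. A call touches at most two names. Consider one of
the $K$ trials, and condition on the following history of the earlier ones: their
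random choices, the values of $H$ on their names $t$, $(\alpha,z)$,
$(\alpha,z+1)$ and on all touched names, and the labels in their calls which were
invalid. The history determines the earlier outcomes. Its effect on $H$ is to
\emph{fix} at most $(K-1)(2T+3)$ values and to \emph{exclude} at most $KT$ labels
from the image.

The current trial can be generated as follows.
\begin{itemize}
\item Draw $G$ from the distribution of $H$ given the history. Call a label
\emph{fresh} if it is neither excluded nor in the image of $G$.
\item Draw a uniform fresh key label $\alpha$, and then uniform distinct fresh
point labels $y_1,\ldots,y_{T+1}$ with key $\alpha$.
\item Draw $t$ and $z$. Give up if the history fixes the value at $t$ or at some
$(\alpha,z+i)$ with $1\leq i\leq T+1$. Otherwise, obtain $H$ from $G$ by setting
$H(t)=\alpha$ and $H(\alpha,z+i)=y_i$ for these $i$.
\end{itemize}
Replacing the values at given unfixed names of a block by distinct fresh labels
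is a symmetric random move on the injections allowed by the history, so it
preserves their uniform distribution. Apply this first to the block of key names
and then to the block of $\alpha$. It follows that the procedure produces the
correct distribution, apart from the event of giving up.

Now consider a \emph{decoy run} of $M$ on $\alpha$ and $y_1$. Its calls are
answered by $\Or_G$, except that $\tst$ accepts $\alpha$ and all the $y_i$, and
that $\nxt(y_i)=y_{i+1}$ for $i\leq T$. Let $U$ consist of the names fixed by the
history, the names touched by the decoy run with respect to $G$, and the preimage
under $G$ of its output, if any. Then $|U|\leq K(2T+3)$, and $U$ is independent
of $(t,z)$. Suppose that:
\begin{enumerate}
\item[(a)] $U$ contains neither $t$ nor any $(\alpha,z+i)$ with $0\leq i\leq T+1$;
\item[(b)] the decoy run never calls $\nxt(y_{T+1})$.
\end{enumerate}
Then we do not give up, and $\Or_H$ answers every call as the decoy does. For
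$\lab$, $\tst$ and $\nxt$, this is because no touched name has been modified. In
a call $\opn(t',x)$ we have $t'\neq t$, hence $H(t')=G(t')\neq\alpha$, and the
answer depends on an unmodified block only. By (a), the output differs from
$G(\alpha,z)=H(\alpha,z)$, so the trial is lost.

Condition (a) fails with probability at most $K(2T+3)(T+3)2^{-n}$. For (b) to
fail within $T$ calls, $M$ must at some point use a label $y_i$ which it has not
yet been given. Up to the first such call the run does not depend on the unseen
$y_i$, each of which is drawn from at least $2^{7n}$ values. Thus (b) fails with
probability at most $T^2 2^{-7n}\leq2^{-n}$. Whatever the history, the trial
succeeds with probability at most
\[
\sigma=\bigl(K(2T+3)(T+3)+1\bigr)2^{-n}=O(2^{-2n/5}).
\]
Hence $\EE[s(H)^K]\leq\sigma^K$, and $\Pr[s(H)\geq2\sigma]\leq2^{-K}$ by Markov's
inequality. The probability that some advice string achieves $2\sigma$ is at most
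$2^{T-K}=2^{-n}$. Since $2\sigma\leq2^{-n/5}$ for large $n$, and there are
countably many machines, the Borel--Cantelli lemma concludes the proof.
\end{proof}

\section{Protocols and Their Common Information}\label{sect:common}

We now turn to what two parties can do with the oracle. In this section $H$ is a
random labelling, \emph{not} conditioned on being injective. The attack will be
derived from the following statement.

\begin{theorem}[Common Information]\label{th:common}
Fix a protocol and an integer $d\geq1$. There are deterministic polynomial-time
algorithms $L_A,L_B$ with oracle $\Gamma_H$ and, for each $\kappa$, a random
string $W$ and distributions $\mathcal{A}_w,\mathcal{B}_w$ on views, indexed by
strings $w$, with the following properties.
\begin{enumerate}
\item Draw $W$, and then draw $V_A^*$ from $\mathcal{A}_W$ and $V_B^*$ from
$\mathcal{B}_W$ independently. Then
\[
\Delta\bigl((L_A(V_A),L_B(V_B),V_A,V_B),\;(W,W,V_A^*,V_B^*)\bigr)\leq\kappa^{-d},
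\]
where the first tuple is distributed over $H$ and the coins of the parties.
\item The distributions $\mathcal{A}_w,\mathcal{B}_w$ do not depend on $H$. Each
is proportional to integer weights of polynomial length, computable in polynomial
space from $1^\kappa$, $w$ and the view.
\end{enumerate}
\end{theorem}

The proof occupies the next three subsections. It compares the protocol with an
auxiliary experiment in which $H$ is only ever evaluated on names.

\subsection{The Auxiliary Experiment}

\subparagraph*{Normal Form.}
We may assume that the protocol consists of $q=q(\kappa)\geq1$ steps. In each
step a predetermined party makes one $\lab$ call, then makes one call of another
kind, and then sends a possibly empty message. The label in the second call is
the \emph{target} of the step. We may also assume that calls are well formed,
that $\nxt$ and $\opn$ are applied to point labels only, and that a party calls
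$\opn(t,x)$ only after its own call $\lab(t)$ has returned the key of $x$. This is
achieved by adding checks and padding every round with dummy steps. A party can
compute its new view from the old one using the oracle, and the old view is a
function of the new one, so the theorem transfers back. Calls to the
$\mathbf{PSPACE}$ oracle are treated as local computation. We set
\[
Q=4q^2,\qquad \eps=\frac{\kappa^{-d}}{100\,qQ},\qquad
n_0=\lceil\log(1/\eps)\rceil .
\]

\subparagraph*{States.}
The experiment follows a fixed schedule. It maintains a public \emph{record} $w$,
which contains the current position in the schedule, all messages, all
announcements, and a list of \emph{published} pairs $(u,H(u))$. The set of
published names is $E$. At the start, all names of level at most $n_0$ are
published; there are polynomially many of them.

Each party $P$ has a \emph{local state} $s_P$, made of its coins and of a table
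of pairs $(u,H(u))$, initially empty. The set of names in the table is $S_P$. The
names in $S_P\setminus E$ are \emph{private} to $P$, and $P$ \emph{owns} their
labels. The state is \emph{separated} if no name is private to both parties.

\begin{definition}[Heavy Names and Quiet Records]
Let $\mu_w$ be the distribution of $(s_A,s_B)$ conditioned on the record being
$w$ and the state being separated, provided this event has positive probability.
A name $u\notin E$ is \emph{heavy} if $\mu_w(u\in S_A\cup S_B)\geq\eps$. The
record is \emph{quiet} if $\mu_w$ is defined and no name is heavy. When $\mu_w$
is undefined, we read all its probabilities as zero.
\end{definition}

The distribution $\mu_w$ depends only on the part of the experiment which
precedes $w$, so it can be used to define what happens next.

\subparagraph*{Operations.}
Two operations read the labelling.
\begin{itemize}
\item \emph{Learning} consists of $1/\eps^2$ iterations. Each one publishes the
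least name which is heavy for the current record, if there is any.
\item A party \emph{fetches} a set $U$ of names, computed from the record and its
local state, as follows. Learning is performed first. The party then adds
$(u,H(u))$ to its table for each $u\in U$.
\end{itemize}

\subparagraph*{Steps.}
Each party runs its machine on its coins. A step of the protocol with active
party $P$ and other party $\bar P$ is carried out in five stages.
\begin{enumerate}
\item $P$ fetches the argument of its $\lab$ call and answers that call. This
determines the target.
\item Learning is performed. Let $X$ be the set of labels which are the target
with $\mu_w$-probability at least $\eps$, so that $|X|\leq1/\eps$. The labels in
$X$ and the keys of the point labels in $X$ are said to be \emph{examined}. Each
party announces which examined labels it owns.
\item $\bar P$ fetches the successors of all point names in its table. Then
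consider each point label $x\in X$ which $\bar P$ owned in stage 2, and the least
name $u$ with $H(u)=x$ which was private to it at that time. The party $\bar P$
announces $H(u^+)$. If in stage 2 the key of $x$ was in $H(E)$ or was owned by
$P$, it announces $u$ as well.
\item Let $x$ be the target. If $x=H(u)$ for some $u\in S_P\cup E$, then $P$
takes the least such $u$, fetches its successor if $u$ is a point name, and
answers its call as if $u=H^{-1}(x)$. Otherwise, if $\bar P$ announced that it
owns $x$, then $P$ answers $\tst$ by $1$, $\nxt$ by the announced label, and
$\opn$ by the announced name (by $\bot$ if there is none). Otherwise $P$ answers
as for an invalid label. When no successor is needed, $P$ fetches the empty set.
\item The message of $P$ is added to the record.
\end{enumerate}
After the last step, learning is performed once more. The final record is $W$.
The view of the machine of $P$ is at all times a function of $w$ and $s_P$.

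\begin{lemma}[Resources]\label{lem:res}
At all times $|S_A\cup S_B|\leq Q$, and so every fetched set has at most $Q$
elements. The probability of reaching a given triple $(w,s_A,s_B)$ is computable
in polynomial space, as an integer over a fixed power of two. The heavy names and
the sets $X$ are computable from $w$ in polynomial space.
\end{lemma}

\begin{proof}
At most $2q$ names are fetched in stages 1 and 4. Every name in a table comes
from one of them by taking successors at most $q$ times. This gives at most
$2q(q+1)\leq Q$ names.

The schedule has polynomially many elementary moves, and all strings involved
have polynomial length. If labels are sampled on demand, the experiment becomes a
deterministic function of a random string of polynomial length. To run its first
$i$ moves on a given string, we need the heavy names and the sets $X$ along the
way. To find them, we enumerate the possible names or labels. For each one we
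enumerate all random strings, recursively run fewer than $i$ moves on each, and
compare two counters. The recursion has polynomial depth and stores polynomially
many bits per level. Counting random strings then gives the probabilities.
\end{proof}

\subsection{Near Independence}

The following lemma is the reason for publishing heavy names. It is a variant of
the independence property of Barak and Mahmoody~\cite{BM17}.

\begin{lemma}[Exchange]\label{lem:swap}
Let $w$ be quiet, and let $\nu_w$ be the product of the two marginals of $\mu_w$.
Then $\Delta(\mu_w,\nu_w)\leq2Q\eps$.
\end{lemma}

\begin{proof}
By induction on the schedule, the experiment reaches $(w,a,b)$ if and only if:
\begin{itemize}
\item the public choices in $w$ follow the rules;
\item for each party, running its part on its coins, with fetches answered from
its table and everything else read from $w$, yields exactly that table and exactly
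its announcements and messages in $w$;
\item the actual coins are those in $a$ and $b$, and $H$ agrees with the
published pairs and with both tables.
\end{itemize}
The first condition depends on $w$ only. The second one is a condition on $(w,a)$
together with a condition on $(w,b)$. If $(a,b)$ is separated, the sets $E$,
$S_A\setminus E$ and $S_B\setminus E$ are disjoint. As the values of $H$ are
independent, the probability of the third condition is then a product of a
function of $(w,a)$ and a function of $(w,b)$. Hence, for suitable $g$ and $h$,
\begin{equation}\label{eq:prod}
\mu_w(a,b)=g(a)\,h(b)\,[(a,b)\text{ is separated}].
\end{equation}

Draw $(a,b)$ and $(a',b')$ independently from $\mu_w$, so that $(a,b')$ has
distribution $\nu_w$. Let $C$ be the event that $(a,b')$ and $(a',b)$ are both
separated. The state $a$ has at most $Q$ private names and, since $w$ is quiet,
each of them occurs in $b'$ with probability less than $\eps$. The same holds for
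$a'$ and $b$, so $C$ fails with probability at most $2Q\eps$. By~(\ref{eq:prod}),
exchanging $b$ and $b'$ is a probability-preserving involution of $C$. For every
set $F$ of pairs we thus have
$\Pr[C\wedge(a,b)\in F]=\Pr[C\wedge(a,b')\in F]$, and the claim follows.
\end{proof}

We can now list the events on which the experiment may depart from the protocol.

\begin{definition}[Failures]
The experiment \emph{fails} if one of the following occurs.
\begin{enumerate}
\item[(F1)] $H$ has a collision at some level above $n_0$.
\item[(F2)] Learning starts in a separated state and ends with a record which is
not quiet.
\item[(F3)] In a fetch, after learning, the fetched set contains a name private
to the other party.
\item[(F4)] In stage 2, after learning, the target is owned by $\bar P$ and is
not in $X$.
\item[(F5)] In stage 2, after learning, the target or an examined label has a
preimage outside $E\cup S_A\cup S_B$.
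\end{enumerate}
\end{definition}

Publishing a name cannot destroy separation, and a fetch can only do so
through~(F3). Hence, until the first failure, the state is separated and every
learning operation ends with a quiet record.

\begin{lemma}[Failures Are Rare]\label{lem:fail}
The experiment fails with probability at most $18\,qQ\eps$.
\end{lemma}

\begin{proof}
We bound the probability that the first failure is of each kind.
\begin{itemize}
\item \underline{Case (F1).} By~(\ref{eq:inj}), the probability is at most
$4^{-n_0}\leq\eps^2$.

\item \underline{Case (F2).} Fix one of the at most $5q$ learning operations. Let
$G_j$ be the event that its $j$-th iteration starts in a separated state and
publishes a name. Whether a name is published, and which one, is determined by
the record. So, conditioned on $G_j$, this name is in $S_A\cup S_B$ with
probability at least $\eps$. No name is published twice, whence
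$\eps\sum_j\Pr[G_j]\leq Q$. If an iteration in a separated state publishes
nothing, the record is quiet and remains so. Thus (F2) implies all the $1/\eps^2$
events $G_j$, and has probability at most $Q\eps$. The total is at most
$5qQ\eps$.

\item \underline{Case (F3).} Fix one of the $3q$ fetches. We may condition on a
quiet record $w$ and on the state being separated. Under $\nu_w$, the fetched set
is independent of the other party's table. It has at most $Q$ names, each of
which is private to the other party with probability less than $\eps$. So (F3)
has probability at most $Q\eps$ under $\nu_w$ and, by Lemma~\ref{lem:swap}, at
most $3Q\eps$ under $\mu_w$. The total is at most $9qQ\eps$.

\item \underline{Case (F4).} Fix a step and condition in the same way. Under
$\nu_w$, the target is independent of the state of $\bar P$. That party owns at
most $Q$ labels, and each label outside $X$ is the target with probability less
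than $\eps$. Using Lemma~\ref{lem:swap} again, we get a total of at most
$3qQ\eps$.

\item \underline{Case (F5).} Fix a step and condition on the whole run so far.
The experiment has read $H$ only on $E\cup S_A\cup S_B$, so all other values are
still uniform. They belong to levels $n>n_0$, where a given label is among them
with probability at most $2^n2^{-4n}\leq\eps^3$. At most $2/\eps+1$ labels are
concerned, so the total is at most $3q\eps^2$.
\end{itemize}
The sum is at most $17qQ\eps+4q\eps^2\leq18qQ\eps$.
\end{proof}

\subsection{Recovering the Record}

It remains to show that the announcements suffice to answer the calls correctly,
and that they tell the listener nothing it could not have found out alone.

\begin{lemma}[Faithfulness]\label{lem:faith}
There are deterministic polynomial-time algorithms $L_A,L_B$ with oracle
$\Gamma_H$ for which the following holds. Run the protocol and the experiment
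with the same $H$ and the same coins. If the experiment does not fail, then its
views are the real views $V_A,V_B$, and $L_A(V_A)=L_B(V_B)=W$.
\end{lemma}

\begin{proof}
Assume there is no failure. A label of level at most $n_0$ has all its preimages
in $E$, and any other label has at most one preimage. The state is separated and
(F5) does not occur. Therefore, in stage 2, the target and each examined label
fall under \emph{exactly one} of four cases:
\begin{equation}\label{eq:four}
\text{invalid},\qquad\text{in }H(E),\qquad
\text{owned by }A,\qquad\text{owned by }B.
\end{equation}

We first show that every call is answered as $\Or_H$ would answer it, so that the
views agree by induction on the steps. This is clear for $\lab$. For the second
call of a step, with target $x$, there are three possibilities.
\begin{itemize}
\item If $x\in H(S_P\cup E)$ in stage 4, the name found by $P$ is $H^{-1}(x)$ and
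the answer is correct.
\item If $x$ is invalid, nobody owns it and $P$ treats it as invalid.
\item Otherwise, by~(\ref{eq:four}), $x$ was owned by $\bar P$ in stage 2. Since
(F4) does not occur, $x\in X$, so the answers to $\tst$ and $\nxt$ are correct.
If the call is $\opn(t,x)$, the normal form guarantees that $t\in S_P$ and that
$H(t)$ is the key of $x$. This key was thus in $H(E)$ or owned by $P$, and
$H^{-1}(x)$ has been announced.
\end{itemize}

We now describe $L_A$; the algorithm $L_B$ is symmetric. It rebuilds the record
move by move. It carries out the actions of $A$ using the coins in $V_A$ and
$\lab$ calls, and it takes the messages of $B$ from $V_A$. It finds the heavy
names and the sets $X$ with the $\mathbf{PSPACE}$ oracle, by Lemma~\ref{lem:res},
and obtains the published pairs by $\lab$ calls. The sets fetched by $B$ do not
appear in the record. This leaves the announcements of $B$, which are of three
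kinds.
\begin{itemize}
\item By~(\ref{eq:four}), $B$ owns an examined label $x$ if and only if
$\tst(x)=1$ and $x\notin H(S_A\cup E)$.
\item The label announced by $B$ for $x$ in stage 3 is $\nxt(x)$.
\item The party $B$ announces the name of $x$ exactly when, in stage 2, the key
of $x$ is $H(t)$ for some $t\in S_A\cup E$. The algorithm knows such a $t$, and
the name is $\opn(t,x)$.
\end{itemize}
By induction on the schedule, $L_A$ outputs $W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:common}]
If $w$ is a quiet final record, let $\mathcal{A}_w$ and $\mathcal{B}_w$ be the
distributions of the two views under $\mu_w$. For any other $w$, let them be
concentrated on fixed views. The second property follows from
Lemma~\ref{lem:res}.

Let $\varphi$ be the probability of failure, and let $\tilde V_A,\tilde V_B$ be
the views in the experiment. By Lemma~\ref{lem:faith}, the real tuple is within
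distance $\varphi$ of $(W,W,\tilde V_A,\tilde V_B)$. Except with probability
$\varphi$, the final record is quiet and the final state is separated.
Conditioned on this and on $W=w$, the local states have distribution $\mu_w$,
which is within $2Q\eps$ of $\nu_w$. By Lemma~\ref{lem:fail}, the total distance
is at most $2\varphi+2Q\eps\leq38\,qQ\eps\leq\kappa^{-d}$.
\end{proof}

\subsection{The Attack}

When the views are independent, either the choice bit can be guessed, or the
receiver knows the two bits of the sender about equally well. The next lemma
makes this quantitative. The threshold it leads to is the one found by Damg\aa rd,
Kilian and Salvail for weak oblivious transfer~\cite{DKS99}.

\begin{lemma}[Independent Views]\label{lem:score}
Let the pair of bits $(m_0,m_1)$ be independent of the pair of bits $(c,o)$, and
let $\hat c,\hat m_0,\hat m_1$ be most likely values of $c,m_0,m_1$. Then the
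\emph{score}
\[
Z=[\hat c=c]+[\hat m_{1-c}=m_{1-c}]+[o\neq m_c]
\]
has expectation at least $3/2$.
\end{lemma}

\begin{proof}
Put $p=\Pr[c=1]$ and $a_i=2\Pr[m_i=\hat m_i]-1\in[0,1]$. By independence,
\begin{align*}
\EE[Z]&\geq\frac{1+|1-2p|}{2}+\frac{1+(1-p)a_1+pa_0}{2}
        +\frac{1-(1-p)a_0-pa_1}{2}\\
&=\frac32+\frac{|1-2p|+(1-2p)(a_1-a_0)}{2}\;\geq\;\frac32 . \qedhere
\end{align*}
\end{proof}

Theorem~\ref{th:common} is a statement on average over $H$, whereas a candidate
might be secure for a small set of labellings. To obtain a conclusion about
almost every $H$, we apply the theorem to many executions at once.

\begin{theorem}[No Oblivious Transfer]\label{th:noot}
For almost every $H$, the second item of Theorem~\ref{th:main} holds.
\end{theorem}

\begin{proof}
There are countably many candidates, so it suffices to consider one. Apply
Theorem~\ref{th:common}, with $d=4$, to the protocol made of $k=\kappa^3$
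independent executions of it. Let $R_j=(m_0^j,m_1^j,c^j,o^j)$ collect the bits of
the $j$-th execution. The first two are functions of the sender's view, and the
last two of the receiver's view.

Given $w$ and a value $r$ of $R_{<j}=(R_1,\ldots,R_{j-1})$, condition
$\mathcal{A}_w\times\mathcal{B}_w$ on $R_{<j}=r$. The result is again a product
distribution. Let $\hat c^j(w,r)$ and $\hat m_i^j(w,r)$ be the most likely values
of $c^j$ and $m_i^j$ under it, taking $0$ in case of a tie or of a condition of
probability zero. These functions are computable in polynomial space. For a tuple
made of two strings $w_A,w_B$ and two views, let $Z_j$ be the score of the $j$-th
execution with the guesses $\hat c^j(w_A,R_{<j})$ and $\hat m_i^j(w_B,R_{<j})$.
Let $\bar Z$ be the average of $Z_1,\ldots,Z_k$.

For the tuple $(W,W,V_A^*,V_B^*)$, the score $Z_j\in[0,3]$ is a function of
$(W,R_1,\ldots,R_j)$, and $\EE[Z_j\mid W,R_{<j}]\geq3/2$ by
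Lemma~\ref{lem:score}. The Azuma--Hoeffding inequality gives
\[
\Pr\Bigl[\bar Z<\frac32-\frac1{4\kappa}\Bigr]
\leq\exp\Bigl(-\frac{2k}{9(4\kappa)^2}\Bigr)=e^{-\kappa/72}.
\]
For the real tuple, the same event has probability at most
$\kappa^{-4}+e^{-\kappa/72}$. Let $\beta_\kappa(H)$ be its probability for a fixed
$H$. By Markov's inequality, $\beta_\kappa(H)>1/(6\kappa)$ has probability at most
$6\kappa(\kappa^{-4}+e^{-\kappa/72})$, which is summable. By the Borel--Cantelli
lemma, for almost every $H$ and all large $\kappa$,
\begin{equation}\label{eq:score}
\EE[\bar Z\mid H]\geq\Bigl(\frac32-\frac1{4\kappa}\Bigr)
\Bigl(1-\frac1{6\kappa}\Bigr)\geq\frac32-\frac1{2\kappa}.
\end{equation}

Each attacker, given its view of a single execution, picks a uniform
$j\in\{1,\ldots,k\}$. It runs $k-1$ further executions by itself, playing both
roles, and inserts the given view at position $j$. It now holds its party's view
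of $k$ executions, and it knows $R_{<j}$. The attacker $\hat A$ computes $w_A$
with $L_A$ and outputs $\hat c^j(w_A,R_{<j})$. The attacker $\hat B$ computes
$w_B$ with $L_B$ and outputs $\hat m^j_{1-c}(w_B,R_{<j})$. For each fixed $H$,
\[
\EE[\bar Z\mid H]=\frac{1+\adv_A}{2}+\frac{1+\adv_B}{2}+\err ,
\]
and the claim follows from~(\ref{eq:score}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Injective labellings have probability at least $2/3$, so one of them satisfies
the conclusions of both Theorem~\ref{th:oneway} and Theorem~\ref{th:noot}. For the
first item, take $M$ to be the machine which evaluates the oracle circuit
described by its advice.
\end{proof}

Fully black-box constructions hold relative to every oracle~\cite{RTV04}, and so
does the construction of oblivious transfer from enhanced trapdoor
permutations~\cite{EGL85,Gol04}. We thus obtain the following corollary, whose
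second half extends Hajiabadi's theorem from fully black-box to relativizing
constructions.

\begin{corollary}[No Relativizing Construction]
There is no relativizing, and hence no fully black-box, construction of oblivious
transfer from recognizable trapdoor permutations. The same holds for
constructions of enhanced trapdoor permutations.
\end{corollary}

Haitner's protocol~\cite{Hai04} works for domains in $\bits^n$ of density
$2^{-O(\log n)}$. This is as far as relativizing constructions can go.

\begin{corollary}[Density Threshold]
Let $g(n)\leq n$ be a polynomial-time computable integer function with
$g(n)=\omega(\log n)$. Relative to the oracle constructed above, there is a
recognizable collection of trapdoor permutations whose domains are subsets of
$\bits^n$ of density at least $2^{-g(n)}$, while oblivious transfer does not
exist.
\end{corollary}

\begin{proof}
For large $n$, use $\mathcal{F}_H$ at level $\ell=\lfloor g(n)/8\rfloor$.
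Represent $(\alpha,y)\in D_\alpha$ by the $8\ell$ bits of $y$, and append
$n-8\ell$ arbitrary bits which the permutation leaves unchanged. The density is
$2^{-7\ell}\geq2^{-g(n)}$. Every polynomial in $n$ is eventually below
$\lfloor2^{\ell/5}\rfloor$. By Theorem~\ref{th:oneway}, polynomial-size circuits
invert with probability at most $2^{-\ell/5}$, which is negligible in $n$.
\end{proof}

\section{A Simple Protocol from Shared Domains}\label{sect:shared}

In the collection $\mathcal{F}_H$, a receiver can move away from a given element
in one direction only. If it can generate permutations of its own on the same
domain, it can take a random walk instead, and this is enough to hide its choice.

\begin{definition}[Shared Domains]
In a collection of trapdoor permutations with \emph{shared domains}, a
probabilistic polynomial-time algorithm $\Setup(1^\kappa)$ outputs the
description $\rho$ of a set $D_\rho\subseteq\bits^\ell$, where $\ell$ is
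polynomial in $\kappa$. The algorithm $\Samp(\rho)$ outputs a uniform element of
$D_\rho$, and $\Gen(\rho)$ outputs a key and a trapdoor for a permutation of
$D_\rho$. Evaluation, inversion and one-wayness are as in
Definition~\ref{def:tdp}, with $\rho$ known to everybody.
\end{definition}

Nothing is assumed about the density of $D_\rho$, about recognizing it, or about
the coins of $\Samp$.

\begin{theorem}[Shared Domains Suffice]\label{th:shared}
Every collection of trapdoor permutations with shared domains yields, in a
black-box way, a three-message semi-honest oblivious transfer in which the choice
bit is statistically hidden.
\end{theorem}

\begin{proof}
Let $J$ be the least power of two with $J\geq6\ell$. We start from the following
basic protocol, where $\langle\cdot,\cdot\rangle$ is the inner product modulo two.
\begin{enumerate}
\item The sender generates $\rho$, two independent keys $\alpha_0,\alpha_1$ with
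their trapdoors, and $x_0\leftarrow\Samp(\rho)$. It sends
$\rho,\alpha_0,\alpha_1,x_0$.
\item The receiver picks a uniform $j\in\{0,\ldots,J-1\}$ and generates keys
$\beta_1,\ldots,\beta_j$. It computes $x_i=f_{\beta_i}(x_{i-1})$ for
$1\leq i\leq j$, and sends $y=f_{\alpha_c}(x_j)$.
\item For $i\in\bits$, the sender sends a uniform $r_i\in\bits^\ell$ and the bit
$m_i\oplus\langle r_i,f_{\alpha_i}^{-1}(y)\rangle$.
\end{enumerate}
The receiver knows $x_j=f_{\alpha_c}^{-1}(y)$ and recovers $m_c$.

\subparagraph*{The Choice Is Partly Hidden.}
Fix $\rho$ and $x_0$, continue the walk for $J$ steps, and let $h_i$ be the
Shannon entropy of $x_i$. Let $\alpha$ be a key independent of the walk. The
element $f_\alpha(x_i)$ is distributed as $x_{i+1}$. Its entropy given $\alpha$
is $h_i$, because $f_\alpha$ is a permutation. Thus the mutual information between
$\alpha$ and $f_\alpha(x_i)$ is $h_{i+1}-h_i$, and these quantities sum over
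$i<J$ to at most $\ell$. Let $(x'_i)$ be an independent walk from $x_0$. By the
inequalities of Pinsker and Jensen,
\[
\Delta\bigl((\alpha,f_\alpha(x_j)),\,(\alpha,x'_{j+1})\bigr)
\leq\sqrt{\frac{\ell\ln2}{2J}}<\frac14 .
\]
The message $y$ depends on the coins of the sender only through $\rho$, $x_0$ and
$\alpha_c$. For either value of $c$, the sender's view is therefore within $1/4$
of the view in which $y$ is replaced by $x'_{j+1}$. The latter does not depend on
$c$, so the views for $c=0$ and $c=1$ are within distance $1/2$.

\subparagraph*{The Other Bit Is Hidden.}
By the Goldreich--Levin theorem~\cite{GL89}, one-wayness implies that
$\langle r,f_\alpha^{-1}(y)\rangle$ is computationally indistinguishable from a
uniform bit, given $\rho$, $\alpha$, a uniform $y\in D_\rho$ and a uniform $r$.
Given such a challenge, set $\alpha_{1-c}=\alpha$ and $r_{1-c}=r$. Generate
$\alpha_c$ with its trapdoor, and generate the coins of the receiver, which
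include the trapdoors of $\beta_1,\ldots,\beta_j$. Obtain $x_j,\ldots,x_0$ from
$y$ by inverting $f_{\alpha_c},f_{\beta_j},\ldots,f_{\beta_1}$ in turn. As these
are permutations, $x_0$ is uniform and independent of the keys and of the
receiver's coins, exactly as in the protocol. Using the challenge bit as the mask
of $m_{1-c}$ completes the receiver's view. That mask can hence be replaced by a
uniform bit without the receiver noticing.

\subparagraph*{Amplification.}
We conclude with the reduction of Cr\'epeau and Kilian~\cite{CK88}. The receiver
picks uniform bits $c_1,\ldots,c_\kappa$ whose exclusive or is $c$, and the sender
picks uniform bits $b_1,\ldots,b_\kappa$ whose exclusive or is $m_0$. They run
$\kappa$ independent copies of the basic protocol in parallel, the $i$-th one on
inputs $(b_i,\,b_i\oplus m_0\oplus m_1)$ and $c_i$. The exclusive or of the
outputs is $m_c$.

Fix the bits of the sender, and let $\mathcal{D}_i^0,\mathcal{D}_i^1$ be the
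distributions of its view of the $i$-th copy for the two values of $c_i$. The
difference between the distributions of its whole view for $c=0$ and $c=1$ is
$2^{1-\kappa}\bigotimes_i(\mathcal{D}_i^0-\mathcal{D}_i^1)$. Their distance is thus
$\prod_i\Delta(\mathcal{D}_i^0,\mathcal{D}_i^1)\leq2^{-\kappa}$. In the view of the
receiver, a hybrid argument replaces the $\kappa$ unused masks by uniform bits.
The view then depends on $m_0,m_1$ only through the $\kappa$ outputs, which are
uniform subject to their exclusive or being $m_c$. It can therefore be simulated
from $c$ and $m_c$.
\end{proof}

It matters that the receiver can generate new keys once the domain has been
fixed. A polynomial number of keys generated \emph{together with} their common
domain is available even relative to $\Gamma_H$: take the product of the domains,
and let each permutation act on its own coordinate.

\section{Conclusion}

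\subparagraph*{Contributions.}
We have separated oblivious transfer from standard trapdoor permutations by an
oracle. The separation covers any polynomial number of rounds, protocols which
are only weakly correct or weakly private, and protocols which are secure only
for infinitely many parameters. It shows that the density condition in Haitner's
theorem is optimal for relativizing constructions. We have also identified a
further sufficient condition, namely the ability to generate fresh keys over a
given domain.

\subparagraph*{Future Work.}
Like any oracle separation, ours does not exclude constructions which use the code
of the permutations. It also does not address non-interactive zero knowledge, the
other application for which enhancements were introduced, or the relations among
the stronger enhancements studied in~\cite{Rot10,GR13}. Finally,
Lemma~\ref{lem:res} uses that only polynomially many elements can be reached from
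a given one in polynomially many steps. It would be interesting to know which
public operations on a sparse domain, between this case and that of
Theorem~\ref{th:shared}, force oblivious transfer to exist.

\subparagraph*{Related Work.}
The closest result on trapdoor permutations is that of Hajiabadi~\cite{Haj18},
who adds to a random collection an oracle that breaks every candidate enhanced
collection. We add only $\mathbf{PSPACE}$, and put the weakness in the structure
of the collection, using random labels in the manner of Shoup's generic
groups~\cite{Sho97}. The round-optimal protocols of Choudhuri et
al.~\cite{CCGJO21} deal with a different weakness of the definition, namely keys
which cannot be certified, whereas the keys of $\mathcal{F}_H$ can.

On the technical side, learning heavy queries goes back to Impagliazzo and
Rudich~\cite{IR89}. Conditioning on disjoint private queries, and the product
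form~(\ref{eq:prod}), are due to Barak and Mahmoody~\cite{BM17}. The idea of
removing a decryption oracle by disclosing what the other party could have
decrypted comes from Gertner et al.~\cite{GKMRV00}. It was developed into a
common-information learner for encryption oracles by Mahmoody, Maji and
Prabhakaran~\cite{MMP14}, which is the closest predecessor of
Theorem~\ref{th:common}. What we add is the treatment of an operation that maps
labels to labels without revealing their names. The protocol of
Section~\ref{sect:shared} masks bits as in~\cite{EGL85,Gol04}, and the entropy
identity in its analysis is familiar from random walks on groups~\cite{KV83}.

\end{document}
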